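\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\T}{\mathbb T}\newcommand{\TT}{\widetilde{\mathbb T}}
\newcommand{\CC}{\mathcal C}\newcommand{\CJ}{\mathcal J}\newcommand{\CM}{\mathcal M}
\newcommand{\CE}{\mathcal E}\newcommand{\CO}{\mathcal O}\newcommand{\CX}{\mathcal X}
\newcommand{\m}{\mathfrak m}\newcommand{\n}{\mathfrak n}\newcommand{\h}{\mathfrak h}
\newcommand{\Ann}{\mathrm{Ann}}\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\rad}{\mathrm{rad}}\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dia}[1]{\langle #1\rangle}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{thm}{Theorem}[section]\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
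\numberwithin{equation}{section}

\begin{document}
\title{Eisenstein ideals and the support of the cuspidal subgroup at arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the support of the cuspidal subgroup of $J_0(N)$, of $J_1(N)$ and of every intermediate Jacobian is exactly the set of maximal Eisenstein ideals. No condition is imposed on the level or on the residue characteristic. For $J_0(N)$ we also determine the annihilator of the cuspidal subgroup at all ordinary maximal ideals, and at all odd primes whose square does not divide $N$. It is the Eisenstein ideal, apart from one explicit family where the index is two.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $N$ be a positive integer and $H$ a subgroup of $(\Z/N\Z)^\times$. Let $\Gamma=\Gamma_H(N)$ consist of the matrices in $\Gamma_0(N)$ with lower right entry in $H$. Write $X$ for its modular curve, $J$ for the Jacobian, and $\CC\subseteq J$ for the finite group generated by differences of cusps. Then $\CC\subseteq\CJ:=J(\Q^{\rm ab})_{\rm tor}$. Both groups are modules over the full Hecke algebra $\T$, generated by the diamond operators and the $T_\ell$ for all primes $\ell$. A maximal ideal $\m\subset\T$ is \emph{Eisenstein} if its Galois representation $\rho_\m$ is not absolutely irreducible.

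Ribet conjectured, originally for $J_0(N)$ with $N$ square-free, that $\CC[\m]\ne0$ for every such $\m$. Let $p$ be the residue characteristic of $\m$. For $J_0(N)$ this is known
\begin{itemize}
\item for $N$ prime (Mazur \cite{Maz}) and for $N$ square-free (Yoo \cite{Y1});
\item when $\rho_\m$ is the sum of the trivial and the cyclotomic character, under restrictions which include $p\neq2$ and $p^2\nmid N$ (Yoo \cite{Y2});
\item for $p\nmid6N$, if $N$ is odd (Ren \cite{Ren}) or belongs to certain other families (Banerjee--Kumar--Majumdar \cite{BKM}).
\end{itemize}
A recent preprint of Najman, Nie, Wei, Zhu and Zou \cite{NNWZZ} proves the generalized Ogg conjecture. This covers the ideals for which $J_0(N)[\m]$ has a non-zero rational point. They also prove that the $p$-primary torsion of $J_1(N)$ over $\Q(\mu_n)$ is cuspidal for $n\mid N$ and $p\nmid n\varphi(n)$, and they exhibit non-cuspidal torsion, for instance on some $J_H(80)$ over $\Q$. So $\CC\ne\CJ$ in general. We show that the supports nevertheless always agree.

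\begin{thm}\label{main}
Let $N$ and $H$ be arbitrary, and let $\m$ be any maximal ideal of $\T$. The following are equivalent:
\begin{enumerate}
\item $\CC[\m]\neq0$;
\item $\CJ[\m]\neq0$;
\item $\m$ is Eisenstein.
\end{enumerate}
\end{thm}

The torsion of $J_0(N)$ over the field of the cusps lies between $\CC$ and $\CJ$. Hence the main theorem of \cite{Ren} holds without either of its hypotheses $2\nmid N$ and $p\nmid 6N$.

One can ask further for the annihilator of $\CC$. Let $\TT$ be the Hecke algebra of $M_2(\Gamma)$, and let $I\subseteq\T$ be the image of the annihilator in $\TT$ of all Eisenstein series. Ribet \cite{Ri} suggested that $\Ann_\T(\CC)=I$ for $J_0(N)$. For $N$ prime this is due to Mazur, and for $N$ square-free it holds away from $6N$ (see \cite{RW}). Put
\[\h_p=\bigl(p,\ T_\ell-1-\ell\ (\ell\nmid N),\ T_\ell-1\ (\ell\mid N),\ \dia d-1\bigr).\]

\begin{thm}\label{ann}
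Let $\Gamma=\Gamma_0(N)$, and let $\m\subset\T$ be a maximal ideal of residue characteristic $p$. If $p^2\mid2N$, assume that $T_p\notin\m$.
\begin{enumerate}
\item If $N$ has at least two prime divisors, all of them are $\equiv1\pmod8$, and $\m=\h_2$, then $I_\m$ has index $2$ in $\Ann_\T(\CC)_\m$.
\item In every other case $\Ann_\T(\CC)_\m=I_\m$.
\end{enumerate}
The assumption cannot be dropped: the equality fails for $N=27$ and $p=3$.
\end{thm}

This settles the question for all odd square-free $N$; the least such level at which equality fails is $697=17\cdot41$. We do not determine the annihilator at the ideals excluded in Theorem~\ref{ann}.

The proof has two parts. After preparations in \S2 and \S3, we treat $p^2\nmid N$ in \S4, where an operator killing $\CC$ gives an endomorphism of the generalized Jacobian. To our recollection, this use of the generalized Jacobian goes back to lectures of Ribet. In \S5 we treat $p^2\mid N$, by constructing modular units whose divisors are divisible by $p$. The twisting operators used there are modelled on the work of Ash and Stevens \cite{AS}; translations also play a role in \cite{NNWZZ}. The theorems are deduced in \S6.

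\medskip
\textbf{Notations}: We fix a prime $p$ and an isomorphism $\C\simeq\overline\Q_p$, and write $\F=\overline\F_p$ and $N=Mp^r$ with $p\nmid M$. The mod $p$ cyclotomic character is $\omega$, the principal character modulo $n$ is $\mathbf 1_n$, and $\rad(n)$ is the product of the primes dividing $n$. Forms of weight two are regarded as differentials, and $f|g$ is the pull-back of $f$ by $g$.

\section{Preliminaries}
\textbf{2.1. }A Hecke correspondence acts on forms by a pull-back followed by a trace. We let it act in the same way on cohomology and on divisors. The transposed action on $J$, used in \cite{Ren}, is conjugate to ours by $w_N$. As $w_N$ preserves $\CC$ and $\CJ$, the choice does not matter.

Let $Y$ be the complement of the cusps in $X$. Put $L=H^1(Y,\Z)$ and $L_0=H^1(X,\Z)$. Let $L_1\subseteq L$ consist of the classes $(2\pi i)^{-1}d\log u$ of the units $u$ on $Y$. Both sublattices are saturated and Hecke stable. We have $L_0\otimes\C\simeq S_2(\Gamma)^2$, and by the Manin--Drinfeld theorem $L_1\otimes\C$ is the space of Eisenstein series. Taking residues identifies $L/L_0$ with the cuspidal divisors of degree zero, so
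\begin{equation}\label{cong}\CC=L/(L_0\oplus L_1).\end{equation}
In particular $I$ kills $\CC$. Put
\[W(\Gamma)=L\otimes\F,\quad V(\Gamma)=L_0\otimes\F,\quad U(\Gamma)=L_1\otimes\F,\quad C(\Gamma)=U(\Gamma)\cap V(\Gamma).\]
By \eqref{cong}, $C(\Gamma)\simeq\CC[p]\otimes\F$.

The space $W(\Gamma)$ consists of the homomorphisms $\Gamma\to\F$ that vanish on elements of finite order, and $V(\Gamma)$ of those that also vanish on parabolic elements. Call $\Gamma$ \emph{$p$-free} if its image $\bar\Gamma$ in $\mathrm{PSL}_2(\Z)$ has no element of order $p$; then $W(\Gamma)=\Hom(\bar\Gamma,\F)$. This holds if $p\ge5$, if $p^2\mid N$, or if $p=3$ and $N$ has a prime divisor $\equiv2\pmod 3$.

A \emph{system} $\mu$ is a family of eigenvalues in $\F$ for the $T_\ell$ with $\ell\ne p$ and the $\dia d$ with $(d,Mp)=1$. A \emph{full system} $\lambda=(\mu,a)$ also assigns an eigenvalue $a$ to $T_p$. A system \emph{occurs} in a module if it has an eigenvector there. The full systems occurring in $U(\Gamma)$ are the reductions of Eisenstein eigenforms. Those occurring in $V(\Gamma)$, or equivalently in $W(\Gamma)/U(\Gamma)$, are the reductions of cuspidal eigenforms. If $\lambda:\T\to\F$ has kernel $\m$, then $\CC[\m]\ne0$ if and only if $\lambda$ occurs in $C(\Gamma)$.

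The twist $\mu(j)$ is the system $T_\ell\mapsto\ell^j\mu(T_\ell)$, $\dia d\mapsto d^{2j}\mu(\dia d)$. The \emph{degree system} $\delta$ is given by
\[\delta(T_\ell)=1+\ell\quad(\ell\nmid M),\qquad\delta(T_\ell)=\ell\quad(\ell\mid M),\qquad\delta(\dia d)=1.\]

\textbf{2.2. }For a prime $\ell$, let $\alpha$ and $\beta$ be the maps $z\mapsto z$ and $z\mapsto\ell z$ from level $N\ell$ to level $N$. Their pull-backs and traces preserve $U$ and $V$, and commute with the diamond operators and the $T_{\ell'}$ for $\ell'\ne\ell$. Moreover $T_\ell\beta^*=\ell\alpha^*$. If $\ell\mid N$ and we use the full preimage of $H$ at level $N\ell$, then
\begin{equation}\label{ord}\beta_*\alpha^*=T_\ell,\qquad\alpha^*\beta_*=T_\ell.\end{equation}
In that case $\alpha^*$ and $\beta_*$ also commute with $T_\ell$, and $\alpha^*$ identifies the completions of the two lattices $L$ at any maximal ideal not containing $T_\ell$. Unless otherwise indicated, $\alpha$ and $\beta$ refer to $\ell=p$.

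\begin{lem}\label{up}
Let $\lambda$ be a full system.
\begin{enumerate}
\item Let $\Gamma'$ arise from $\Gamma$ by enlarging $H$, or by lowering the level as in \eqref{ord}. If $\lambda$ occurs in $C(\Gamma')$, then it occurs in $C(\Gamma)$.
\item Let $H\subseteq H'$ have index prime to $p$, with $\lambda(\dia d)=1$ for $d\in H'$. Then $\lambda$ occurs in $V(\Gamma_H(N))$ if and only if it occurs in $V(\Gamma_{H'}(N))$, and likewise for $C$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), push-forward (by $\beta$ in the second case) is a Hecke equivariant surjection of the cuspidal groups. For (2), use restriction and corestriction.
\end{proof}

\begin{lem}\label{descent}
Let $\Gamma$ be $p$-free, and let $\bar\Gamma'$ be a normal subgroup of index $p$ in $\bar\Gamma$. Let $P\in V(\Gamma')$ be a $\Gamma$-invariant eigenvector for a commuting family of Hecke operators compatible with restriction and corestriction. If its eigenvalues do not occur in $V(\Gamma)$, then $P$ is the restriction of an element of $U(\Gamma)$. In particular $P\in C(\Gamma')$.
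\end{lem}
\begin{proof}
The corestriction of $P$ lies in $V(\Gamma)$ and has the same eigenvalues, so it is zero. Its value at a generator $\gamma$ of $\bar\Gamma/\bar\Gamma'$ is $P(\gamma^p)$. Hence $P$ extends to some $Q\in W(\Gamma)$ with $Q(\gamma)=0$. Replace $Q$ by its component in the relevant generalized eigenspace. This component lies in $U(\Gamma)$, since the eigenvalues do not occur in $W(\Gamma)/U(\Gamma)$.
\end{proof}

The main theorem of \cite{Y1} says that, for $\Gamma_0(D)$ with $D$ square-free, $\CC[\m]\neq0$ for every maximal ideal $\m$ containing $T_\ell-1-\ell$ for all $\ell\nmid D$. Taking $D=\rad(N)$ and using \eqref{ord} and Lemma~\ref{up}, we obtain the following.

\begin{lem}\label{yoo}
Suppose that $\pm H$ has index prime to $p$ in $(\Z/N\Z)^\times$. Let $\lambda$ occur in $V(\Gamma)$, with $\lambda(\dia d)=1$ for all $d$, $\lambda(T_\ell)=1+\ell$ for $\ell\nmid N$, and $\lambda(T_\ell)\ne0$ for $\ell\mid N$. Then $\lambda$ occurs in $C(\Gamma)$.\qed
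\end{lem}

\section{Maximal Eisenstein ideals and their Eisenstein series}
Let $f=\sum a_nq^n\in S_2(\Gamma)$ be a normalized eigenform with character $\varepsilon$, and let $\rho_f$ be its $p$-adic representation. We use the following known facts.
\begin{itemize}
\item[(G1)] Let $\ell\mid M$. The conductor exponent of $\rho_f$ at $\ell$ is at most $v_\ell(N)$. If $a_\ell\ne0$, then locally at $\ell$ the representation $\rho_f$ has an unramified quotient character taking Frobenius to $a_\ell$ \cite{Ca}. We have $a_\ell\ne0$ if $v_\ell(N)$ equals $1$ or the conductor exponent of $\varepsilon$ \cite[\S4.6]{Mi}.
\item[(G2)] If $a_p$ is a unit, then locally at $p$ there is an unramified quotient character whose value at Frobenius is congruent to $a_p$ \cite[Theorem 2.1.4]{Wi}.
\item[(G3)] The reduction of $\rho_f$ is absolutely irreducible, already locally at $p$, in two cases: if $r=0$ and $a_p$ is not a unit (Fontaine, \cite[Theorem 2.6]{Ed}); and if $r=1$, $\varepsilon$ is ramified at $p$ and $0<v_p(a_p)<1$ (\cite[Theorem 6.11]{Sa}, applied to modular forms in \S6 there).
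\end{itemize}

Now suppose that the reduction $\lambda=(\mu,a)$ of $f$ is Eisenstein. The semisimplified reduction of $\rho_f$ is then $\phi_1\oplus\phi_2$, where $\phi_i=\psi_i\omega^{k_i}$ and $\psi_i$ is unramified at $p$. The next lemma extends the local analysis in \cite[\S4]{Ren}.

\begin{lem}\label{moduli}
We can regard $\psi_i$ as a Dirichlet character modulo an integer $M_i$, in such a way that $\rad(M)\mid M_1M_2\mid M$ and
\[\mu(T_\ell)=\psi_1(\ell)\ell^{k_1}+\psi_2(\ell)\ell^{k_2}\qquad\text{for all }\ell\ne p.\]
\end{lem}
\begin{proof}
Let $\ell\mid M$, let $n=v_\ell(N)$, and let $c_i$ be the conductor exponent of $\phi_i$ at $\ell$. By (G1), $c_1+c_2\le n$. If $a_\ell\ne0$, then one character, say $\phi_1$, is unramified at $\ell$ with $\phi_1(\ell)=\mu(T_\ell)$. Take $v_\ell(M_1)=0$ and $v_\ell(M_2)=\max(1,c_2)$.

If $a_\ell=0$, take $v_\ell(M_i)=\max(1,c_i)$ for both $i$. The sum exceeds $n$ only if $n=1$ or $\{c_1,c_2\}=\{0,n\}$. In the latter case $\varepsilon$ has conductor exponent $n$. Both cases contradict $a_\ell=0$.
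\end{proof}

Let $\chi_1,\chi_2$ be Dirichlet characters modulo $N_1,N_2$, not necessarily primitive, with even product. Unless $\chi_1$ is principal and $N_2=1$, there is an Eisenstein eigenform $E(\chi_1,\chi_2)$ of weight two, level $N_1N_2$ and character $\chi_1\chi_2$, with Dirichlet series $L(s,\chi_1)L(s-1,\chi_2)$ \cite[\S4.7]{Mi}. Its $T_\ell$-eigenvalue is $\chi_1(\ell)+\ell\chi_2(\ell)$ for every $\ell$. For $\F$-valued characters we use their Teichm\"uller lifts.

\begin{remark}\label{avoid}
When we lift $\mu$ in this way, $N_i$ will be $M_i$ or $pM_i$. The excluded case then forces $\mu=\delta$. If some prime $\ell\equiv1\pmod p$ divides $M$, we can avoid it by taking $(M_1,M_2)=(\rad(M)/\ell,\ell)$. This does not change the eigenvalues modulo $p$.
\end{remark}

\section{Hecke algebras and the generalized Jacobian}
In this section $r\le1$, and $\TT$ is tensored with $\Z_p$. Let $e\in\TT\otimes\Q$ be the projector onto the cusp forms. Let $\CM$ be the lattice of forms for $\Gamma$ with $q$-expansion in $\Z_p[[q]]$; it is $\TT$-stable \cite[\S12]{DI}. Let $\CM^*\supseteq\CM$ be the lattice obtained by dropping the condition on the constant term, and let $\CE^*$ be the set of Eisenstein series in $\CM^*$.

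\begin{lem}\label{const}
\begin{enumerate}
\item $\CM^*$ is $\TT$-stable, and $a_1(tf)$ is a perfect pairing $\TT\times\CM^*\to\Z_p$.
\item For a maximal ideal $\m\subset\TT$ we have
\begin{equation}\label{split}\CM^*_\m=\CM_\m+\CE^*_\m,\end{equation}
except possibly when $p\le3$, $r=0$, $\m=\h_p$, and the image of $H$ in $(\Z/\ell\Z)^\times/\pm1$ has order divisible by $p$ for every $\ell\mid N$.
\item For $\Gamma_0(N)$, \eqref{split} can fail only if $\m=\h_2$ and every $\ell\mid N$ is $\equiv1\pmod8$. For such $N$ and $p=2$ we have $[\CM^*:\CM]\le2$.
\end{enumerate}
\end{lem}
\begin{proof}
The lattice $\CM$ lies in Katz's ring of $p$-adic modular functions. That ring satisfies the $q$-expansion principle modulo every $p^k$. For an integer $d$ prime to $Np$, it has an algebra automorphism that induces $d^2\dia d$ on $\CM$ \cite[\S\S5.2--5.4]{Ka}. So if $g\in\CM$ is congruent to a constant modulo $p^k$, then $d^2\dia dg\equiv g\pmod{p^k}$. In other words
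\begin{equation}\label{katz}(d^2\dia d-1)\CM^*\subseteq\CM.\end{equation}
Thus $\CM^*$ is stable under the $\dia d$, hence under the $T_\ell$, and (1) follows from $a_n(f)=a_1(T_nf)$.

The constant term embeds $A=\CM^*/\CM$ in $\Q_p/\Z_p$. On $A$, the operator $T_\ell$ acts as $1$ if $\ell\mid N$, and as $1+\ell\dia\ell$ otherwise. Assume $A\ne0$.

Let $r=1$. Taking $d\equiv1\pmod N$ in \eqref{katz} shows that $A$ is killed by $p$ if $p$ is odd, and by $8$ if $p=2$. Also $\omega^2$ is trivial on $H$ by \eqref{katz}. Hence the level $p$ series $E(\mathbf 1_1,\omega^{-2})$ lies in $\CE^*$. Its constant term $\frac12L(-1,\omega^{-2})$ has valuation $-1$ for odd $p$, and equals $1/24$ for $p=2$. So it generates $A$.

Let $r=0$. Now \eqref{katz} gives $24A=0$, so $p\le3$ and $A$ is supported at $\h_p$. In fact $12A=0$. Otherwise $p=2$ and some $g\in\CM$ has $g\equiv1\pmod8$. By the $q$-expansion principle, $g^2\equiv E_4=c_4\pmod{16}$ as algebraic modular forms. Evaluate at the curve $y^2+txy+y=x^3$ over $\Z_2^{\rm ur}[[t]]$, which has discriminant $t^3-27$. We get
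\[(g_0+g_1t+\cdots)^2\equiv t^4-24t\pmod{16}.\]
This forces $4\mid g_0$ and $2\mid g_1$, and then the coefficient of $t$ gives a contradiction.

For $\ell\mid N$, let $H_\ell\subseteq\{1,\dots,\ell-1\}$ represent the image of $\pm H$. The average of $E(\mathbf 1_1,\chi)$ over the characters $\chi$ modulo $\ell$ trivial on $H_\ell$ is
\[-\frac\ell4\sum_{b\in H_\ell}B_2(b/\ell)+\sum_{n\ge1}\Bigl(\sum_{d\mid n,\ (d\bmod\ell)\in H_\ell}d\Bigr)q^n\ \in\CE^*.\]
Its constant term is $\equiv-\ell\,|H_\ell/{\pm1}|/12\pmod{\Z_p}$ for odd $\ell$, and is $1/24$ for $\ell=2$. So it generates $A$ when $p\nmid|H_\ell/{\pm1}|$. This proves (2).

For (3) we may assume that $p\le3$ and that every $\ell\mid N$ is $\equiv1\pmod{2p}$. Then $\Gamma_0(N)$ has an elliptic point of order $p$, at which all forms of weight two vanish. Take a model with good reduction of the corresponding elliptic curve. If $p=3$, then $j=0$ and $v_3(c_6)=3/2$; a form $g\equiv1\pmod3$ would satisfy $g^3\equiv E_6=-c_6\pmod 9$, which is impossible. So $A=0$. If $p=2$, then $j=1728$ and $v_2(c_4)=2$; a form $g\equiv1\pmod4$ would satisfy $g^2\equiv c_4\pmod8$, which is impossible. So $|A|\le2$. If some $\ell\mid N$ is $\equiv5\pmod8$, then $E(\mathbf 1_1,\mathbf 1_\ell)$, with constant term $(\ell-1)/24$, generates $A$.
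\end{proof}

\begin{lem}\label{endo}
If $t\in\TT$ kills $\CC\otimes\Z_p$ and $T_p\notin\m$, then $te\,\CM_\m\subseteq\CM_\m$.
\end{lem}
\begin{proof}
By linearity we may assume that $t$ lies in the Hecke algebra over $\Z$ and kills $\CC$. Then $teL\subseteq L_0$ by \eqref{cong}. Let $\widetilde J$ be the generalized Jacobian of $X$ for the reduced divisor of cusps, so that $\widetilde J(\C)=M_2(\Gamma)^\vee/H_1(Y,\Z)$. Some multiple $nte$ is a Hecke operator, and as an endomorphism of $\widetilde J$ it kills $\widetilde J[n]$. Therefore $te$ is an endomorphism of $\widetilde J$.

Let $\CO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, and let $\CX$ be the normalization in $X$ of the $j$-line over $\CO$. This curve is semistable. The cusps are disjoint sections in its smooth locus, with the usual parameters $q^{1/h}$ as formal coordinates. The special fibre is irreducible if $r=0$. If $r=1$ it has two components, which contain the cusps $x/y$ with $p\mid y$ and with $p\nmid y$ respectively. For $\Gamma_1(p^r)\cap\Gamma(M')$, with $M\mid M'$, $p\nmid M'$ and $M'\geq3$, these facts are in \cite[\S\S10.9, 13.11]{KM}. They pass to the finite quotient $\CX$ by \cite[Proposition 10.3.48]{Liu}.

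It follows that $\widetilde J$ extends to a semi-abelian scheme over $\CO$, an extension of $\mathrm{Pic}^0_{\CX/\CO}$ by a torus. Its invariant differentials form the lattice $\Lambda$ of sections of the dualizing sheaf with at most simple poles along the cusps. Endomorphisms extend to semi-abelian models \cite[Proposition I.2.7]{FC}, so $te\Lambda\subseteq\Lambda$.

Let $v(f)$ be the least valuation of a coefficient of $f$ at $\infty$. The order of a differential along a component can be read off at any cusp on that component. So $\Lambda=\CM\otimes\CO$ if $r=0$, and we are done. If $r=1$, then $\Lambda$ is defined by $v(f)\ge0$ and $v(f|w_N)\ge0$. We have
\[(T_pf)|w_N=f|w_N|\mat p001+\sum_{j=1}^{p-1}f|\gamma_j|\mat N{-y_j}0p,\qquad\gamma_j=\mat j{x_j}p{y_j}\in\SL_2(\Z).\]
The cusps $j/p$ lie on the component of $\infty$ and have width prime to $p$. Hence
\[v((T_pf)|w_N)\ge\min\{1+v(f|w_N),\ v(f)\},\]
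and so $T_p^k\CM\subseteq\Lambda$ for large $k$. As $T_p$ is invertible on $\CM_\m$, we get $\CM_\m\otimes\CO\subseteq\Lambda\subseteq\CM\otimes\CO$. The lemma follows.
\end{proof}

\begin{prop}\label{sat}
Suppose that $T_p\notin\m$ and that \eqref{split} holds. If $t\in\TT_\m$ kills $\CC_\m$, then $te\in\TT_\m$. Consequently $\Ann_\T(\CC)_\m=I_\m$.
\end{prop}
\begin{proof}
By Lemma~\ref{endo}, $te\CM^*_\m=te\CM_\m\subseteq\CM_\m$. So $te\in\TT_\m$ by duality. This operator kills the Eisenstein series and agrees with $t$ on cusp forms.
\end{proof}

\begin{prop}\label{small}
Let $r\le1$, and let $\lambda=(\mu,a)$ be Eisenstein and occur in $V(\Gamma)$. Then $\lambda$ occurs in $C(\Gamma)$. If moreover $r=1$ and $H$ is a $p$-group, then some $(\mu(j),a')$ with $a'\ne0$ occurs in $C(\Gamma)$.
\end{prop}
\begin{proof}
(a) \emph{The case $a\ne0$.} By (G2) we may assume that $\phi_1=\psi_1$ and $\psi_1(p)=a$. Take $\chi_1=\psi_1$ modulo $M_1$ and $\chi_2=\phi_2\omega^{-1}$ modulo $p^rM_2$. Then $E(\chi_1,\chi_2)$ is a form for $\Gamma$ that lifts $\lambda$. By Remark~\ref{avoid}, such a series is available unless $r=0$, $\lambda=(\delta,1)$ and $p\nmid\varphi(N)$, and in that case Lemma~\ref{yoo} applies.

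So assume that both a cusp form and an Eisenstein series belong to $\m=\ker\lambda$. Then $e$ is a non-trivial idempotent of $\TT_\m\otimes\Q$, and cannot lie in the local ring $\TT_\m$. If \eqref{split} holds, Proposition~\ref{sat} with $t=1$ gives $\CC_\m\ne0$.

There remains the exception in Lemma~\ref{const}(2). By Lemma~\ref{yoo} we may assume that $p$ divides the index of $\pm H$. Put $D=\rad(N)$. Then each $\ell\mid D$ is $\equiv1\pmod{2p}$, and $2p^2\mid\varphi(D)$. Let $s$ be the M\"obius function. On $X_0(D)$ consider
\[Z=\sum_{d\mid D}s(d)[1/d],\qquad u=\prod_{d\mid D}\eta(dz)^{24s(d)}=q^{\pm\varphi(D)}(1-24q+\cdots).\]
We have $\mathrm{div}\,u=\pm\varphi(D)Z$, and $d\log u$ is a multiple of $E(\mathbf 1_1,\mathbf 1_D)$. So the Hecke eigenvalues of $Z$ reduce to $\lambda$. By Lemma~\ref{up}, it suffices to show that $p$ divides the order $n$ of the class of $Z$.

If $D$ is prime, $n$ is the numerator of $(D-1)/12$ (Ogg; see \cite{Maz}), which is divisible by $p$. If $D$ is composite, then $v_p(\varphi(D)/24)>0$. The modular function $u^{n/\varphi(D)}$ has bounded denominators, hence integral coefficients by Gauss's lemma. So $24n/\varphi(D)$ is an integer, and again $p\mid n$.

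(b) \emph{The case $a=0$.} By (G3), $r=1$. Let $f$ be a cuspidal eigenform lifting $\lambda$, and let $\omega^k$ be the $p$-part of its character.

If $\omega^k=1$, then $f$ is $p$-old, since otherwise $a_p$ would be a root of unity. So $\mu$ occurs at level $M$, for the image of $H$, with non-zero $T_p$-eigenvalue by (G3). By (a) it has an eigenvector $P$ in $C$ at that level. Then $\beta^*P\in C(\Gamma)$ is killed by $T_p$, and it is non-zero because $\deg\beta$ divides $p^2-1$. For the last assertion, apply (a) to the ordinary $p$-stabilization.

If $\omega^k\ne1$, then $a_p\bar a_p=p$, so $v_p(a_p)=1$ by (G3). The Atkin--Lehner operator $w$ at $p$ identifies $X$ with $X_{H'}(N)$, where $H'$ is obtained from $H$ by inverting the $p$-component. It carries the system $\mu$ to $\mu(-k)$. On cusp forms whose character has $p$-part $\omega^k$, the product $T_p\cdot w^{-1}T_pw$ is $p$ times a diamond operator \cite[\S1]{AL}. Hence $f|w$ is ordinary. By (a), some $(\mu(-k),a')$ with $a'\ne0$ has an eigenvector $P'\in C(\Gamma_{H'}(N))$. Then $w^{-1}P'\in C(\Gamma)$ has full system $(\mu,0)$. Finally, $H'=H$ if $H$ is a $p$-group.
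\end{proof}

\section{Cuspidal points at levels divisible by $p^2$}
\textbf{5.1. }For $s\ge0$, let $\Delta_s=\Gamma_{H_s}(Mp^s)$, where $H_s$ is the Sylow $p$-subgroup of $(\Z/Mp^s\Z)^\times$. On $\Delta_1$ we have the homomorphisms
\[\kappa^+\mat abcd=b\bmod p,\qquad\kappa^-\mat abcd=c/p\bmod p.\]
For $\ell\neq p$, the operator $T_\ell$ on homomorphisms is conjugation by $\mat100\ell$, followed by corestriction from a subgroup of index $\ell+1$ or $\ell$. The conjugation multiplies $\kappa^\pm$ by $\ell^{\mp1}$, and $\dia d$ multiplies it by $d^{\mp2}$. So $\kappa^\pm$ has system $\delta(\mp1)$. In the same way, a homomorphism depending only on $d\bmod M$ has system $\delta$.

For $s\ge1$, conjugation by $\mat p001$ identifies $\Delta_{s+1}$ with $\Delta_s\cap\ker\kappa^+$, and turns $\beta^*$ into restriction. Thus $\ker\beta^*\subseteq\F\kappa^+$. In particular $\beta^*$ is injective on $V(\Delta_s)$. Since $\Delta_2=\ker\kappa^-$, the kernel of $\alpha^*$ on $W(\Delta_1)$ lies in $\F\kappa^-$.

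For $s\ge2$, the translation $\tau:z\mapsto z+1/p$ normalizes $\Delta_s$. It acts on $W(\Delta_s)$, preserves $U$ and $V$, and satisfies $\tau^p=1$. One has
\[T_\ell\tau^u=\tau^{\ell u}T_\ell\quad(\text{all }\ell),\qquad\dia d\tau^u=\tau^{d^2u}\dia d.\]
For $0\le j\le p-2$ put $R_j=\sum_{u\in\F_p}u^j\tau^u$, with $0^0=1$. These operators have the following properties.
\begin{itemize}
\item $R_j$ sends vectors with system $\mu$ to vectors with full system $(\mu(-j),0)$.
\item The $R_j$ together with $1$ span the group algebra $\F[\tau]$.
\item $R_0$ spans the unique minimal ideal of $\F[\tau]$. So $R_0y\ne0$ implies $R_jy\ne0$ for all $j$.
\item $R_0\alpha^*=\beta^*T_p$ on $W(\Delta_1)$, as one sees on $q$-expansions.
\end{itemize}

\begin{lem}\label{para}
Let $x\in W(\Delta_1)$ satisfy $\dia dx=d^kx$ for $d\equiv1\pmod M$, where $0\le k\le p-2$.
\begin{enumerate}
\item If $0\le j<k$, then $R_j\alpha^*x\in V(\Delta_2)$.
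\item If $T_px=0$, then $\alpha^*x\in V(\Delta_2)$.
\item For all $0\le j\le p-2$ we have $\alpha^*R_j\alpha^*x\in V(\Delta_3)$.
\end{enumerate}
\end{lem}
\begin{proof}
Conjugate by $\mat p001$. Then $\Delta_1\supset\Delta_2\supset\Delta_3$ become
\[\Delta^-=\{\gamma\in\Delta_0:\gamma\equiv\mat10*1\bmod p\}\ \supset\ \Delta=\Delta_0\cap\Gamma(p)\ \supset\ \Delta\cap\Gamma_0(p^2).\]
The map $\alpha^*$ becomes restriction, and $\tau$ becomes conjugation by $\mat1101$. It suffices to check vanishing on unipotent elements, since $-1\in\Delta$ when $p=2$. As $\Delta_0\supseteq\Gamma(M)$, every unipotent element of $\Delta$ is a power of $\pi^p$ for some unipotent $\pi\in\Delta_0$ that is non-trivial modulo $p$. Let $v=(v_1,v_2)\in\F_p^2$ be a non-zero column vector fixed by $\pi$. We claim that there is $c\in\F$ with
\begin{equation}\label{res}x(g\pi^pg^{-1})=c\cdot(gv)_1^{\,p-1-k}\qquad(g\in\Delta_0).\end{equation}

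The left side is invariant under multiplying $g$ on the left by $\Delta^-$ and on the right by $\pi$. Since $\Delta_0/\Delta=\SL_2(\F_p)$, it is a function of $gv$ invariant under lower unipotent matrices. If $(gv)_1=0$, then $g\pi g^{-1}\in\Delta^-$, and the value is $p\,x(g\pi g^{-1})=0$. Otherwise the value depends only on $(gv)_1$, and $\mat{d^{-1}}00d$ multiplies it by $d^k$. This proves \eqref{res}. Consequently
\[(R_j\alpha^*x)(\pi^p)=c\sum_{u\in\F_p}u^j(v_1+uv_2)^{p-1-k}.\]

If $j<k$, the summand has degree less than $p-1$ in $u$, so the sum is zero. This gives (1). The sum is also zero if $v_2=0$. If $v_2\ne0$, the powers of $\pi$ in $\Delta\cap\Gamma_0(p^2)$ are powers of $(\pi^p)^p$, on which every homomorphism $\Delta\to\F$ vanishes. This gives (3).

For (2), choose $g$ with $gv=(1,0)$. Then $\pi'=g\pi g^{-1}$ generates $\Delta_1/\Delta$. By \eqref{ord}, $T_px$ is the corestriction of $x|_\Delta$ to $\Delta_1$. So $c=x(\pi'^p)=(T_px)(\pi')=0$.
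\end{proof}

\textbf{5.2. }We now construct the required cuspidal points.

\begin{prop}\label{big}
Let $r\ge2$, and let $\mu$ be an Eisenstein system occurring in $V(\Delta_r)$. Then $(\mu,0)$ occurs in $C(\Delta_r)$.
\end{prop}
\begin{proof}
By Lemma~\ref{up}, it is enough to find $(\mu,0)$ in $C(\Delta_s)$ for some $1\le s\le r$.

\medskip
(a) \emph{Suppose that $\mu$ is not a twist of $\delta$.} Write $\phi_1=\psi_1\omega^{-j}$ and $\phi_2=\psi_2\omega^{i+1}$ with $0\le i,j\le p-2$. Interchanging $\phi_1$ and $\phi_2$ replaces $i+j$ by $2p-4-i-j$. So we may assume that $k=i+j\le p-2$.

If $i>0$, use $E(\psi_1,\psi_2\omega^k)$ with moduli $M_1$ and $pM_2$. It provides an eigenvector $x\in U(\Delta_1)$ for $(\mu(j),\psi_1(p))$. By Lemma~\ref{para}(1), $R_j\alpha^*x$ lies in $C(\Delta_2)$, and it has full system $(\mu,0)$. It is non-zero, because $R_0\alpha^*x=\psi_1(p)\beta^*x$ and $x\notin\F\kappa^+$.

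If $i=0$, use $E(\psi_1\omega^{-j},\psi_2)$ with moduli $pM_1$ and $M_2$. It provides an eigenvector $x\in U(\Delta_1)$ for $(\mu,0)$. By Lemma~\ref{para}(2), $\alpha^*x\in C(\Delta_2)$. It is non-zero because $x\notin\F\kappa^-$.

\medskip
(b) \emph{Suppose that $\mu=\delta=\delta(1)$.} The equality $\delta=\delta(1)$ means that $p\le3$ and that every $\ell\mid M$ is $\equiv1\pmod p$. We use induction on $r$. If $\delta$ occurs in $V(\Delta_{r-1})$, then it has an eigenvector $P\in C(\Delta_{r-1})$, by induction or by Proposition~\ref{small}. Then $\beta^*P$ is as required. So assume that $\delta$ does not occur in $V(\Delta_{r-1})$.

The $\delta$-eigenspace of $V(\Delta_r)$ is stable under the $R_j$, hence under $\tau$. It therefore contains a $\tau$-invariant vector $P\ne0$. If $\Delta_{r-1}$ is $p$-free, Lemma~\ref{descent} gives $P\in\beta^*U(\Delta_{r-1})$. Thus $P\in C(\Delta_r)$ and $T_pP=0$.

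If $\Delta_{r-1}$ is not $p$-free, then $r=2$. Also $M>1$, as $X_0(4)$ and $X_0(9)$ have genus zero. By Remark~\ref{avoid}, the construction in (a) with $i=j=0$ is available. Since $\ker\kappa^-=\Delta_2$ is $p$-free, $\kappa^-$ is non-zero on an elliptic element, so $\kappa^-\notin W(\Delta_1)$. Hence $\alpha^*x\ne0$, as required.

\medskip
(c) \emph{Suppose that $\mu$ is a twist of $\delta$ and that $\delta\ne\delta(1)$.} Then $p$ is odd and $\Delta_1$ is $p$-free.

Let $r\ge3$. The series $E(\mathbf 1_M,\mathbf 1_p)$ provides an eigenvector $x\in U(\Delta_1)$ for $(\delta,1)$. By Lemma~\ref{para}(3), the vector $\alpha^*R_j\alpha^*x=R_j\alpha^*\alpha^*x$ lies in $C(\Delta_3)$, and it has full system $(\delta(-j),0)$. For $j=0$ it equals $\alpha^*\beta^*x$, which is the restriction of $x$ to $\ker\kappa^+\cap\ker\kappa^-$. This is non-zero, since $\delta\ne\delta(\pm1)$ implies $x\notin\F\kappa^++\F\kappa^-$. So the vector is non-zero for all $j$, and every twist of $\delta$ is obtained.

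Now let $r=2$. Suppose that some twist of $\delta$ occurs in $V(\Delta_1)$. By Proposition~\ref{small}, some $(\delta(i),a)$ with $a\ne0$ has an eigenvector $P\in C(\Delta_1)$. As $R_0\alpha^*P=a\beta^*P\ne0$, the vectors $R_j\alpha^*P\in C(\Delta_2)$ again give every twist.

It remains to show that if no twist of $\delta$ occurs in $V(\Delta_1)$, then none occurs in $V(\Delta_2)$. Under this assumption no $\ell\mid M$ is $\equiv1\pmod p$. For otherwise a non-zero homomorphism $(\Z/\ell\Z)^\times\to\F$, applied to $d$, would be an element of $V(\Delta_1)$ with system $\delta$. For $s=1,2$, let $W_s\subseteq W(\Delta_s)$ be the sum of the generalized eigenspaces of the twists of $\delta$.

We count the Eisenstein series contributing to $W_s$, using the standard basis indexed by pairs of primitive characters. All characters that appear for $\Delta_1$ and $\Delta_2$ have order prime to $p$. So the pairs contributing to $\delta(j)$ are the Teichm\"uller lifts of $(\omega^j,\omega^j)$ and $(\omega^{j+1},\omega^{j-1})$.

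For $\ell\mid M$, the characteristic polynomial of $T_\ell$ on the local old space at $\ell$ reduces to $X^{v_\ell(M)-1}(X-\ell^j)(X-\ell^{j+1})$. The required root $\ell^{j+1}$ is simple. Hence a pair contributes $s+1-c$ dimensions, where $c$ is the number of its characters ramified at $p$. One dimension is lost in total, because $E_2$ is not holomorphic and its non-holomorphic term has system $\delta$. Summing over $j$ modulo $p-1$ gives
\[\dim\bigl(W_s\cap U(\Delta_s)\bigr)=2\bigl((s+1)(p-1)-2(p-2)\bigr)-1=\begin{cases}3,&s=1,\\2p+1,&s=2.\end{cases}\]

By assumption $W_1\subseteq U(\Delta_1)$. As $\kappa^+\in W_1$, we get $\dim\beta^*W_1=2$. Identify $\Delta_2$ with $\Delta=\ker\kappa^+\subset\Delta_1$, and let $W_2'\subseteq W_2$ be the subspace of homomorphisms vanishing at $\mat1p01$. It is $\tau$-stable and has codimension at most one. Its $\tau$-invariant elements extend to $\Delta_1$, and so lie in $\beta^*W_1$. Since $(\tau-1)^p=0$, it follows that $\dim W_2'\le2p$. Thus $\dim W_2\le2p+1$ and $W_2\subseteq U(\Delta_2)$. So no twist of $\delta$ occurs in $W(\Delta_2)/U(\Delta_2)$, nor therefore in $V(\Delta_2)$.
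\end{proof}

\section{Proof of the main theorems}
\begin{proof}[Proof of Theorem~\ref{main}]
Since $\CC\subseteq\CJ$, (1) implies (2). The constituents of the $\m$-adic Tate module over $\overline\Q_p$ are twists of the $\rho_f$ with $f$ belonging to $\m$. So if $\rho_\m$ is absolutely irreducible, every constituent of $J[\m]\otimes_{\F_p}\F$ has dimension two. The Galois action on $\CJ[\m]$ is abelian, so then $\CJ[\m]=0$. Thus (2) implies (3).

Assume (3), and let $\lambda=(\mu,a)$ have kernel $\m$. If $r\le1$, apply Proposition~\ref{small}. Let $r\ge2$. We may assume $-1\in H$, and we use induction on the index of $H$.

If $p$ divides this index, choose $H'\supset H$ with $[H':H]=p$. Then $\lambda(\dia d)=1$ for $d\in H'$, and $\Gamma_{H'}(N)$ is $p$-free. If $\lambda$ occurs in $V(\Gamma_{H'}(N))$, we conclude by induction and Lemma~\ref{up}(1). If it does not, we conclude by Lemma~\ref{descent}.

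If the index is prime to $p$, Lemma~\ref{up}(2) reduces us to $\Gamma=\Delta_r$. For $a=0$, apply Proposition~\ref{big}. For $a\ne0$, the full system $\lambda$ occurs in $V(\Delta_1)$ by \eqref{ord}. It then occurs in $C(\Delta_1)$ by Proposition~\ref{small}, and in $C(\Delta_r)$ by Lemma~\ref{up}(1).
\end{proof}

\begin{remark}
For odd $p$, our definition of an Eisenstein ideal agrees with reducibility over $\T/\m$, the definition used in \cite{Ren}. For $p=2$ the absolute notion is necessary. The elliptic curve $y^2=x^3-x^2-2x+1$ gives an ideal $\m$ with residue field $\F_2$ for which $\rho_\m$ has image of order three. This representation is irreducible over $\F_2$, yet $\CC[\m]\ne0$ by Theorem~\ref{main}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{ann}]
If $\m$ is not Eisenstein, both ideals are the unit ideal at $\m$. So let $\m$ be Eisenstein.

(a) \emph{The case $T_p\notin\m$.} By \eqref{ord} we may assume $r\le1$. Proposition~\ref{sat} and Lemma~\ref{const}(3) give the equality, unless $\m=\h_2$ and every $\ell\mid N$ is $\equiv1\pmod8$.

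(b) \emph{The case left open in (a).} By \eqref{ord} we may assume that $N$ is square-free. At a prime level $\ell$ we have $\T/I\simeq\Z/n\Z\simeq\CC$, where $n$ is the numerator of $(\ell-1)/12$ \cite[II.9.7, II.11.1]{Maz}. So equality holds there. It also follows that $E=E(\mathbf 1_1,\mathbf 1_\ell)$ is congruent modulo $n$, apart from its constant term, to a cusp form $f$. The constant term of $(E-f)/n$ has $2$-adic valuation $-1$.

Now let $N$ be composite, and put $e'=1-e$. All Eisenstein series belong to $\m$. By the form just constructed and Lemma~\ref{const}(3), $[\CM^*:\CM]=2$. The cusp forms in $\CM^*$ lie in $\CM$, so also $[e'\CM^*:e'\CM]=2$. The elements of $\CE^*$ are the forms
\[F=\sum_{d\mid N}r_d\,q\frac{d}{dq}\log\eta(dz),\qquad r_d\in\Z_2,\quad\sum r_d=0.\]
The constant term $\sum dr_d/24$ is integral, because every $d\equiv1\pmod8$. So $\CE^*\subseteq e'\CM$. As $\TT$ surjects onto $\Hom(\CE^*,\Z_2)$, every linear form $e'\CM\to\Z_2$ is $g\mapsto a_1(tg)$ for some $t\in\TT$.

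An element $t\in\TT$ maps into $I\otimes\Z_2$ if and only if $te'\in\TT$, that is, if and only if $a_1(te'\CM^*)\subseteq\Z_2$. So the index is two, provided that
\[t\text{ kills }\CC\otimes\Z_2\iff a_1(te'\CM)\subseteq\Z_2.\]
The implication from left to right follows from Lemma~\ref{endo}.

For the converse, note that $X_0(N)$ is smooth over $\Z_2$ with disjoint rational cusps. Hence residues identify $e'\CM$ with the cuspidal divisors of degree zero over $\Z_2$. Let $g\in e'\CM$ and $F=tg$; we must show that $F\in L_1\otimes\Z_2$. The coefficients $a_n(F)=a_1(tT_ng)$ are integral, so $F\in\CE^*$.

For $\ell\mid N$, the operator $T_\ell$ acts on each pair of cusps exchanged by $w_\ell$ through the matrix $\mat10{\ell-1}\ell$, which is the identity modulo $2$. So $a_n(F)\equiv a_1(F)\pmod2$ for $n\mid N$. On the other hand, for $n\mid N$,
\[a_n(F)=-\sum_{d\mid n}r_d\,d\,\sigma(n/d)\equiv r_n\pmod2.\]
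Thus all the $r_d$ have the same parity. Since $N$ is composite, $\sum_{\ell\mid d}r_d$ is even for each $\ell\mid N$. An eta quotient of weight zero is a function on $X_0(N)$ when $\prod d^{r_d}$ is a square and $\sum dr_d\equiv\sum(N/d)r_d\equiv0\pmod{24}$ \cite[Proposition 3.2.1]{Lig}. These conditions hold $2$-adically for $F$, so $F\in L_1\otimes\Z_2$.

(c) \emph{The case $T_p\in\m$.} By the hypothesis and (G3), $p$ is odd and $r=1$. All forms belonging to $\m$ are $p$-stabilizations of forms of level $M$. These forms of level $M$ are ordinary by (G3). They belong to a single maximal ideal $\n$, by (G2) and because only one $\phi_i$ is unramified at $p$.

Let $u\in\TT_\n$ be the unit root of $X^2-T_pX+p$. Choose Frobenius lifts $\sigma_\pm$ at $p$ on which the $p$-adic cyclotomic character takes the values $\pm1$. For every eigenform in question, cuspidal or not, the trace of $\sigma_\pm$ is the eigenvalue of $u\pm u^{-1}$. By Chebotarev's theorem, $u$ lies in the $\Z_p$-algebra generated by the $T_\ell$ with $\ell\nmid N$. So $\TT_\n$ is generated by the operators away from $p$.

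The map $\iota=\beta^*-\alpha^*pu^{-1}:L_\n\to L_\m$ commutes with these operators and satisfies $T_p\iota=\iota\,pu^{-1}$. The two lattices have the same rank, and $\alpha_*\iota=T_p-p(p+1)u^{-1}$ is invertible. So $\iota$ is an isomorphism. It identifies the Hecke algebras, the ideals $I$ and the groups $\CC$ at $\n$ and at $\m$. Now (a) applies at level $M$.

(d) \emph{The example $N=27$.} Here $\T=\Z$, and the cusp form is $f=\eta(3z)^2\eta(9z)^2=q-2q^4-q^7+\cdots$. The Eisenstein series
\[G=\tfrac12\bigl(E(\mathbf 1_3,\mathbf 1_3)+E(\omega,\omega)\bigr)=\sum_{n\equiv1\ (3)}\sigma(n)q^n=q+7q^4+8q^7+\cdots\]
agrees with $f$ modulo $9$ beyond Sturm's bound, which is $6$. So $f\equiv G\pmod9$, and $I\subseteq9\Z$. The cusps are defined over $\Q(\mu_3)$, so the $3$-part of $\CC$ embeds in $J(\F_4)$. Since $a_2(f)=0$, the Frobenius over $\F_4$ is $-2$, and $J(\F_4)=J[3]$. Hence $3$ kills $\CC\otimes\Z_3$ but does not lie in $I\otimes\Z_3$.
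\end{proof}

\end{document}
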